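\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\init}{\mathrm{in}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\title{K-stability of birationally rigid Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a birationally rigid Fano variety is K-stable if its alpha invariant is at least $\frac12$ or if it is locally factorial. In particular, every birationally rigid Fano manifold admits a K\"ahler--Einstein metric.
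\end{abstract}

\maketitle

\section{Introduction}

Birational rigidity and K-stability both restrict the singularities of anticanonical divisors on a Fano variety. Odaka and Okada \cite{OO} found a first connection between them, proving slope stability for birationally superrigid Fano manifolds of index one with base point free anticanonical system. Kim, Okada and Won \cite[Conjecture 1.9]{KOW18} then conjectured that birationally rigid Fano varieties are K-stable. The main general result is due to Stibitz and Zhuang \cite{SZ}: a birationally \emph{superrigid} Fano variety is K-stable if its alpha invariant is at least $\frac12$. Their criterion was refined in \cite{Z} and reproved in \cite{AZ}. The conjecture has also been verified for many explicit families \cite{Z,Suz,dF,KOW23,CO}, most recently for all quasi-smooth threefold weighted complete intersections \cite{Oka}.

Superrigidity enters \cite{SZ} through the Noether--Fano inequality, which makes every movable anticanonical boundary canonical. This fails on every rigid variety that is not superrigid. In this paper we show that rigidity is nevertheless enough, and that in the locally factorial case the alpha invariant is not needed at all.

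\begin{defn}
The alpha invariant of a Fano variety $X$ is
\[\alpha(X)=\inf\{\lct(X;D)\mid 0\le D\sim_\bQ -K_X\}.\]
\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be a birationally rigid Fano variety of dimension $n\ge2$. Assume that
\begin{enumerate}
\item $\alpha(X)\ge\frac12$, or
\item $X$ is locally factorial.
\end{enumerate}
Then $X$ is K-stable.
\end{thm}

Part (2) proves the conjecture of Kim, Okada and Won for smooth varieties. Together with \cite{CDS,Tian} it gives:

\begin{cor}
Every birationally rigid Fano manifold admits a K\"ahler--Einstein metric.
\end{cor}

Quasi-smooth Fano threefold weighted hypersurfaces of index one are birationally rigid \cite{CP}, though often not superrigid, and have alpha invariant at least $\frac12$ \cite{KOW23}. So part (1) recovers their K-stability, which was completed by Campo and Okada \cite{CO}. Next, K-semistable Fano varieties have alpha invariant at least $\frac1{n+1}$ by \cite[Theorem 3.5]{FO}. Hence we get the following bound, obtained in \cite[Theorem 1.6]{SZ} for superrigid varieties of index one with $|-K_X|$ base point free.

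\begin{cor}
A locally factorial birationally rigid Fano variety of dimension $n\ge 2$ has $\alpha(X)\ge\frac1{n+1}$.
\end{cor}

Theorem \ref{thm:main} rests on two statements about prime divisors $F$ over $X$. They involve the log discrepancy $A_X(F)$, the expected vanishing order $S_X(F)$, and the pseudo-effective and movable thresholds $\tau_X(F)$ and $\eta_X(F)$ of $-K_X$ (see Definition \ref{defn:invariants}). Consider the condition
\begin{equation}\tag{$*$}\label{eq:star}
S_X(F)<A_X(F)\quad\text{for every $F$ with }\ \eta_X(F)<A_X(F).
\end{equation}
On a superrigid variety every $F$ has $\eta_X(F)<A_X(F)$. The first statement deals with the remaining divisors on a rigid variety.

\begin{thm}\label{thm:rigid}
Let $X$ be a birationally rigid Fano variety of dimension $n\ge 2$ satisfying \eqref{eq:star}. Then $S_X(F)<A_X(F)$ for every dreamy prime divisor $F$ over $X$ with $\tau_X(F)\le 2A_X(F)$.
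\end{thm}

\begin{thm}\label{thm:factorial}
Let $X\not\cong\bP^n$ be a locally factorial Fano variety of Picard number $1$ and dimension $n\ge2$. Then $X$ satisfies \eqref{eq:star}.
\end{thm}

For Theorem \ref{thm:rigid}, we use Sarkisov links to move the pluri-anticanonical forms that are not klt along $F$ to a model on which \eqref{eq:star} applies to $F$. We then compare the volume functions of $F$ on the two models. For Theorem \ref{thm:factorial}, we cut out an isolated lc center with basis type divisors and apply Nadel vanishing. That argument builds on the cutting procedure of Angehrn and Siu \cite{AS}, the differentiation of Ein, K\"uchle and Lazarsfeld \cite{EKL}, and the compatible bases of Abban and Zhuang \cite{AZ}. Apart from its control of a filtration, our Proposition \ref{prop:center} is a statement of Fujita type. It and the counting argument in its proof should be compared with the recent work on Fujita's freeness conjecture \cite{Han,OAI}, whose results we do not use.

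We make no claim about rigid varieties that are not locally factorial and have $\alpha(X)<\frac12$.

\section{Preliminary}

\subsection{Notation and conventions}

The ground field is $\bC$, and $\bN$ contains $0$. A Fano variety is a projective klt variety $X$ with $-K_X$ ample. Its dimension is denoted by $n$ and is always at least $2$. A movable boundary is a positive rational multiple of a linear system without fixed components. When discussing singularities we represent it by an average of many general members. Degrees of pluri-anticanonical sections are always multiples of the Cartier index of $K_X$. For multiplier ideals and Nadel vanishing see \cite{Laz}.

A basis of a finite dimensional vector space is \emph{compatible} with a filtration if every step is spanned by basis vectors. Any two filtrations have a common compatible basis (see \cite{AZ}).

\subsection{K-stability}

\begin{defn}\label{defn:invariants}
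Let $X$ be a Fano variety and $F$ a prime divisor on a resolution $\pi:\widehat X\to X$. Write $\vol(-K_X-xF)$ for the volume of $-\pi^*K_X-xF$.
\begin{enumerate}
\item $A_X(F)$ is the log discrepancy of $F$.
\item $\tau_X(F)$ (resp.\ $\eta_X(F)$) is the supremum of $\ord_F(B)$ over all effective $\bQ$-divisors (resp.\ movable boundaries) $B\sim_\bQ-K_X$.
\item $S_X(F)=\frac1{(-K_X)^n}\int_0^\infty\vol(-K_X-xF)\,\mathrm dx$.
\item $F$ is \emph{dreamy} if $\bigoplus_{m,j\ge0}H^0(\widehat X,-m\pi^*K_X-jF)$ is finitely generated.
\end{enumerate}
\end{defn}

\begin{thm}[\cite{Fuj,Li}]\label{thm:valuative}
A Fano variety $X$ is K-stable if and only if $S_X(F)<A_X(F)$ for all dreamy prime divisors $F$ over $X$.
\end{thm}

When $F$ is fixed we drop it from the notation and set
\[c_X=\tau_X-A_X,\qquad P_X(t)=\frac{\vol(-K_X-(A_X+t)F)}{(-K_X)^n}.\]
Thus $P_X$ decreases from $1$ to $0$ on $[-A_X,c_X]$, and $S_X<\tau_X$. If $c_X>0$, then
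\begin{equation}\label{eq:S-A}
S_X-A_X=\int_0^{c_X}P_X(t)\,\mathrm dt-\int_{-A_X}^0(1-P_X(t))\,\mathrm dt.
\end{equation}

\begin{lem}\label{lem:convex}
The function $P_X$ has a continuous negative derivative on $(-A_X,c_X)$. Both $P_X^{1/n}$ and $(1-P_X)^{1/n}$ are concave on $[-A_X,c_X]$. If $S_X\ge A_X$, then $P_X(0)\ge(\frac n{n+1})^n>\frac13$.
\end{lem}

\begin{proof}
Take the Okounkov body of $-\pi^*K_X$ for a flag starting with $F$. By \cite[\S4]{LM}, its projection to the first coordinate $x_1$ is $[0,\tau_X]$, and $P_X(t)$ is the proportion of the body where $x_1\ge A_X+t$. The first two assertions follow from the Brunn--Minkowski inequality. The barycenter has $x_1=S_X$, so the last one is Gr\"unbaum's inequality \cite{Gru}: a half-space containing the barycenter of a convex body contains at least $(\frac n{n+1})^n$ of its volume.
\end{proof}

The next lemma is contained in the proofs of \cite[Theorem 1.2]{SZ} and \cite[Lemma 4.2]{Z}. It comes from the fact that suitable multiples of two distinct prime divisors span a movable pencil.

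\begin{lem}\label{lem:SZ}
Let $X$ be a $\bQ$-factorial Fano variety of Picard number $1$, and $F$ a prime divisor over $X$.
\begin{enumerate}
\item $(n+1)S_X\le\tau_X+(n-1)\eta_X$.
\item Suppose that $\eta_X<\tau_X$. Then there is a prime divisor $D$ on $X$, say with $-K_X\sim_\bQ\iota D$, such that $\ord_F(\iota D)=\tau_X$ and $\ord_F(B)\le\eta_X$ for every effective $B\sim_\bQ-K_X$ whose support does not contain $D$. Moreover, $\vol(-K_X-xF)$ is a constant multiple of $(\tau_X-x)^n$ on $[\eta_X,\tau_X]$.
\end{enumerate}
\end{lem}

\subsection{Birational rigidity}

A terminal $\bQ$-factorial Fano variety $X$ of Picard number $1$ is \emph{birationally rigid} if every Mori fiber space birational to $X$ is isomorphic to $X$. The birational map itself need not be an isomorphism. A \emph{Mori model} of such an $X$ is a variety $Y\cong X$ together with a birational map $X\dashrightarrow Y$. We use this map to identify both function fields with one field $K$.

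The spaces $R_m(Y)=H^0(Y,-mK_Y)$ then all lie in $(\Omega^n_{K/\bC})^{\otimes-m}$. Put $R(Y)=\bigoplus_mR_m(Y)$. For $\sigma\in(\Omega^n_{K/\bC})^{\otimes-m}$ and a prime divisor $E$ on a normal model of $K$, let $o_E(\sigma)$ be the order of $\sigma$ along $E$ as a rational pluri-anticanonical form on that model. This does not depend on the model. If $\dv_Y(\sigma)$ is the divisor of $\sigma$ on $Y$, then
\[o_E(\sigma)=\ord_E(\dv_Y(\sigma))-m(A_Y(E)-1).\]

We need one step of the Sarkisov program \cite{Cor}.

\begin{lem}\label{lem:link}
Let $X$ be birationally rigid. Let $U\subseteq R_m(X)$ be a subspace defining a movable linear system $\cM$ such that $(X,\frac1m\cM)$ is not canonical. Then there are a Mori model $Y$ and a prime divisor $E$ on $Y$, exceptional over $X$, such that $U\subseteq R_m(Y)$ and $o_E(\sigma)>0$ for all $\sigma\in U$. If $X$ is locally factorial, then $(A_X(E)-1)E\sim-kK_Y$ for some integer $k\ge1$.
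\end{lem}

\begin{proof}
Let $M=\frac1m\cM$ and let $\lambda<1$ be its canonical threshold. By \cite{Cor,BCHM} there is an extremal extraction $f:\widetilde X\to X$, with $\widetilde X$ terminal and $\bQ$-factorial, whose exceptional divisor $E$ is crepant for $(X,\lambda M)$. Put $a=A_X(E)-1>0$. Then $\ord_E(M)=a/\lambda>a$, so $o_E>0$ on $U$.

Let $\widetilde M$ be the strict transform of $M$. As $-(K_{\widetilde X}+\lambda\widetilde M)$ is nef and big, the $(K_{\widetilde X}+\lambda\widetilde M)$-MMP ends with a fibration $Y\to T$ \cite{BCHM}. For $\lambda'$ slightly less than $\lambda$, it is also an MMP for the terminal pair $(\widetilde X,\lambda'\widetilde M)$, whose boundary is movable. Hence $Y$ is terminal and $Y\to T$ is a Mori fiber space. By rigidity, $Y$ is a Mori model.

Suppose that this MMP contracts $E$. Then $X\dashrightarrow Y$ is a birational contraction between $\bQ$-factorial varieties of Picard number $1$, hence an isomorphism. But a contracted divisor has positive discrepancy for the resulting pair, whereas $E$ is crepant for $(X,\lambda M)$. So $E$ is a divisor on $Y$. All other prime divisors on $Y$ are divisors on $X$, and thus $U\subseteq R_m(Y)$.

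If $X$ is locally factorial, then $\mathrm{Cl}(X)=\bZ H_X$ with $H_X$ ample and Cartier, and $-K_X\sim rH_X$. The same holds on $Y$ with the same $r$. The push-forward of $f^*H_X$ to $Y$ is linearly equivalent to $dH_Y$ for some integer $d$. Pushing forward $-K_{\widetilde X}\sim rf^*H_X-aE$ gives $aE\sim(d-1)rH_Y\sim-(d-1)K_Y$, and $d-1>0$ since $a>0$.
\end{proof}

\subsection{Monomial valuations}

This subsection is used only for Theorem \ref{thm:factorial}. Let $Z$ be a smooth variety, not necessarily projective, and order $\bQ^r$ lexicographically. Take a birational morphism $Z'\to Z$ and a subvariety $T\subseteq Z'$ at whose generic point $Z'$ is smooth. Let $x_1,\dots,x_p$ be regular parameters at that point, with the exceptional locus locally contained in $(x_1\cdots x_p=0)$. Positive weights $\gamma_1,\dots,\gamma_p\in\bQ^r$ define a \emph{monomial valuation} $\nu$ and its log discrepancy:
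\[\nu\Big(\sum c_ax^a\Big)=\min\{a\cdot\gamma\mid c_a\neq0\},\qquad A(\nu)=\sum A_Z(x_i=0)\,\gamma_i.\]
We allow the trivial valuation ($r=p=0$). We say that $\nu$ \emph{refines} $\mu$ if $\mu$ consists of the first $j$ coordinates of $\nu$ for some $j\le r$.

Let $\ell_\epsilon(y)=\sum\epsilon^iy_i$ for $y\in \bQ^r$. For small $\epsilon>0$, the weights $\ell_\epsilon(\gamma_i)$ define a real quasi-monomial valuation $\nu_\epsilon$ in the sense of \cite{JM}, with log discrepancy $\ell_\epsilon(A(\nu))$. For each function $g$ we have $\nu_\epsilon(g)=\ell_\epsilon(\nu(g))$ when $\epsilon$ is small enough. It follows that $\nu(\Delta)\le A(\nu)$ if $(Z,\Delta)$ is lc at the generic point of the center of $\nu$. When equality holds we call $\nu$ an \emph{lc place}. Its center is then $Z$ or an lc center.

\begin{lem}\label{lem:refine}
Let $(Z,\Delta)$ be lc with $\Delta\ge 0$. Let $\nu$ be an lc place with values in $\bQ^r$ and center $W$, and let $W'\subsetneq W$ be an lc center. Then $\nu$ is refined by an lc place with values in $\bQ^{r+1}$ and center $W'$.
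\end{lem}

\begin{proof}
Let $(Z',\Delta')\to(Z,\Delta)$ be a dlt model. For small $\epsilon$, the valuation $\nu_\epsilon$ is an lc place, so it is monomial in the components of $\lfloor\Delta'\rfloor$ through some stratum. One stratum $T$ occurs for a sequence $\epsilon\to0$. Hence $\nu$ is monomial in the components through $T$, say with weights $\gamma_i$. By \cite[Corollary 11]{Kol}, every lc center contained in the image of $T$ is the image of a stratum contained in $T$. Choose such a stratum $T'\subseteq T$ over $W'$. Give the components through $T$ the weights $(\gamma_i,0)$, and the other components through $T'$ the weight $(0,\dots,0,1)$.
\end{proof}

\section{Proofs}

We first treat Theorem \ref{thm:rigid}, then deduce Theorem \ref{thm:main}, and end with Theorem \ref{thm:factorial}.

Let $X$ be birationally rigid, and fix a prime divisor $F$ over $X$ with $c_X>0$. For a form $\sigma$ of degree $m$ put $w(\sigma)=o_F(\sigma)-m$. On every Mori model $Y$ we have
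\[w(\sigma)=\ord_F(\dv_Y(\sigma))-mA_Y.\]
Thus $c_Y$ is the supremum of $w(\sigma)/m$ over nonzero $\sigma\in R_m(Y)$, and $P_Y(t)$ is the asymptotic proportion of $R_m(Y)$ on which $w\ge tm$. Note that $\dim R_m(Y)$ does not depend on $Y$. Set
\[R^+_m=\{\sigma\in R_m(X)\mid w(\sigma)\ge0\},\qquad R^+=\bigoplus\nolimits_m R_m^+.\]
Call a Mori model $Y$ \emph{admissible} if $R^+\subseteq R(Y)$. In that case $c_Y\ge c_X$, and $P_Y(t)\ge P_X(t)$ for $t\ge0$. The following lemma shows that any increase of $c$ forces an increase of $P$.

\begin{lem}\label{lem:gain}
If $Y$ is admissible, then for $0<t<c_X$ we have
\[P_Y(t)\ge P_X(t)-\frac{c_Y-c_X}{n}P_X'(t).\]
\end{lem}

\begin{proof}
Write $c=c_X$ and $P=P_X$. We may assume that $c_Y>c$. Take $0\ne\sigma\in R_l(Y)$ with $w(\sigma)=\gamma l$ and $\gamma>c$. Then $\sigma$ has a pole on $X$. Since $X$ is $\bQ$-factorial of Picard number $1$, after replacing $\sigma$ by a power its polar divisor on $X$ is $\dv_X(s)$ for some $s\in R_b(X)$. Write $w(s)=\theta b$. As $\sigma s\in R_{l+b}(X)$, we have $\gamma l+\theta b\le c(l+b)$, that is,
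\begin{equation}\label{eq:pole}
(\gamma-c)l\le(c-\theta)b.
\end{equation}

Let $U_m=\{\rho\in R_m(X)\mid w(\rho)\ge tm\}$, and let $C_m\subseteq U_m$ be a complement of $U_m\cap sR_{m-b}(X)$. Since $Y$ is admissible and $\gamma>t>0$,
\begin{equation}\label{eq:sum}
U_m+\sigma C_{m-l}+\sigma^2C_{m-2l}+\cdots\subseteq\{\rho\in R_m(Y)\mid w(\rho)\ge tm\}.
\end{equation}
This sum is direct. Indeed, given a relation $\sum_{j\le J}\sigma^j\rho_j=0$ with $J\ge1$, the section $\rho_J=-\sum_{j<J}\sigma^{j-J}\rho_j$ vanishes on $\dv_X(s)$, with multiplicities. So $s$ divides $\rho_J$, and $\rho_J=0$.

Division by $s$ identifies $U_m\cap sR_{m-b}(X)$ with the subspace of $R_{m-b}(X)$ where $w\ge tm-\theta b$. Put $\Phi(x,y)=x^nP(y/x)$. Fix an integer $N$, apply \eqref{eq:sum} to $\sigma^k$, $s^k$ and $m=kNl$, and let $k\to\infty$. We get
\[(Nl)^n\big(P_Y(t)-P(t)\big)\ge\sum_{b/l<i<N}\big(\Phi(il,ilt)-\Phi(il-b,ilt-\theta b)\big).\]
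As $i\to\infty$, the $i$-th term is $(il)^{n-1}b\,\big(nP(t)+(\theta-t)P'(t)+o(1)\big)$. Letting $N\to\infty$ gives
\[P_Y(t)-P(t)\ge\frac b{nl}\big(nP(t)+(\theta-t)P'(t)\big).\]
The concavity of $P^{1/n}$ gives $nP(t)\ge-(c-t)P'(t)$. So the right hand side is at least $-\frac{b(c-\theta)}{nl}P'(t)$, which is at least $-\frac{\gamma-c}nP'(t)$ by \eqref{eq:pole}. Now let $\gamma\to c_Y$.
\end{proof}

If $F$ is dreamy over $X$, then $R^+$ is finitely generated. We then fix $m_0$ such that $R^+_{m_0}$ generates $\bigoplus_kR^+_{km_0}$. A form is regular on a normal variety as soon as one of its powers is. Hence $Y$ is admissible as soon as $R_m^+\subseteq R_m(Y)$ for one positive multiple $m$ of $m_0$.

\begin{lem}\label{lem:descent}
If $F$ is dreamy over $X$, then there is an admissible model $Y$ with $\eta_Y<A_Y$.
\end{lem}

\begin{proof}
First, $A_Y$ is bounded as $Y$ runs over the admissible models. Indeed, Lemma \ref{lem:gain} at one fixed $t$ bounds $c_Y$, since $P_Y\le1$ and $P_X'(t)<0$. The concavity of $(1-P_Y)^{1/n}$ gives
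\[\Big(\frac{A_Y}{A_Y+c_Y}\Big)^n\le1-P_Y(0)\le1-P_X(0)<1,\]
which then bounds $A_Y$. Choose $e$ with $-eK_X$ very ample. Choose a multiple $m$ of $m_0$ such that $m>2(ne+1)A_Y$ for all admissible $Y$, and put
\[U(Y)=\{\sigma\in R_m(Y)\mid w(\sigma)\ge-m/2\}.\]

Take an admissible $Y$ for which $\dim U(Y)$ is maximal. Suppose that $U(Y)$ defines a movable linear system $\cM$. Then $F$ has log discrepancy at most $\frac12$ for $(Y,\frac1m\cM)$, so this pair is not canonical. Lemma \ref{lem:link} gives a Mori model $Y'$ with $U(Y)\subseteq U(Y')$, on which all elements of $U(Y)$ vanish along a divisor. This model is admissible because $R_m^+\subseteq U(Y)$. By maximality $U(Y)=U(Y')$. So, replacing $Y$ by $Y'$ if necessary, we may assume that $U(Y)$ has a fixed component on $Y$.

We now argue as in \cite[Theorem 1.6]{SZ}. Let $M\sim_\bQ-K_Y$ be a movable boundary and let $\cJ=\cJ(Y,(m-ne)M)$. This ideal is trivial in codimension one. By Nadel vanishing and Castelnuovo--Mumford regularity, $\cJ\otimes\cO_Y(-mK_Y)$ is globally generated. Its sections therefore have no fixed component, and cannot all lie in $U(Y)$. They vanish along $F$ to order greater than $(m-ne)\ord_F(M)-A_Y$. Hence $(m-ne)\eta_Y-A_Y\le m(A_Y-\frac12)$, that is,
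\[(m-ne)(\eta_Y-A_Y)\le(ne+1)A_Y-\frac m2<0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose that $S_X\ge A_X$. Then $0<c_X\le A_X$. Let $Y$ be given by Lemma \ref{lem:descent}. Since $Y\cong X$ satisfies \eqref{eq:star}, we have $S_Y<A_Y$. Since $\eta_Y<A_Y<\tau_Y$, Lemma \ref{lem:SZ} gives
\[P_Y(t)=p\,(1-t/c_Y)^n\quad\text{for }0\le t\le c_Y,\qquad p=P_Y(0).\]
We claim that $p<\frac12$. The concave function $(1-P_Y)^{1/n}$ lies below its tangent line at $0$, so
\[1-P_Y(t)\le(1-p)\Big(1+\frac{pt}{(1-p)c_Y}\Big)^n\quad\text{for }-A_Y\le t\le0.\]
By \eqref{eq:S-A} we get $0>(n+1)(S_Y-A_Y)\ge pc_Y-\frac{(1-p)^2}pc_Y$, which proves the claim.

Put $\delta=c_Y-c_X$ and $q=P_X(0)$, so that $q\le p<\frac12$. By Lemma \ref{lem:gain},
\begin{equation}\label{eq:ode}
P_X(t)-\frac\delta nP_X'(t)\le p\,(1-t/c_Y)^n\quad\text{for }0<t<c_X.
\end{equation}
Integrating gives
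\[(n+1)\int_0^{c_X}P_X(t)\,\mathrm dt<\frac{c_X+\delta}2-\delta q.\]
On the other hand, by \eqref{eq:S-A} and the concavity of $(1-P_X)^{1/n}$,
\[(n+1)\int_0^{c_X}P_X(t)\,\mathrm dt\ge(n+1)\int_{-A_X}^0(1-P_X(t))\,\mathrm dt\ge A_X(1-q)\ge c_X(1-q).\]
Together these give $(\delta-c_X)(\frac12-q)>0$. Hence $\delta>c_X$, that is, $\delta>c_Y/2$. Now \eqref{eq:ode} implies $P_X(t)-\frac{c_Y}{2n}P_X'(t)\le\frac12\exp(-nt/c_Y)$, which we rewrite as
\[-\frac{\mathrm d}{\mathrm dt}\Big(\exp(-2nt/c_Y)P_X(t)\Big)\le\frac n{c_Y}\exp(-3nt/c_Y).\]
Integrating over $(0,c_X)$ gives $q\le\frac13$. This contradicts Lemma \ref{lem:convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1). Then $\tau_X(F)\le2A_X(F)$ for all $F$, so \eqref{eq:star} holds by Lemma \ref{lem:SZ}(1). Hence $X$ is K-stable by Theorems \ref{thm:rigid} and \ref{thm:valuative}.

Assume (2). Since $\bP^n$ is not birationally rigid, \eqref{eq:star} holds by Theorem \ref{thm:factorial}. Suppose that $F$ is dreamy and $S_X\ge A_X$. Then $\eta_X\ge A_X$ by \eqref{eq:star}, and $\tau_X>2A_X$ by Theorem \ref{thm:rigid}.

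Let $G$ be any prime divisor on $X$. The supremum of $\frac1m\ord_F(\dv_X(\sigma))$ over all $m$ and all $\sigma\in R_m(X)$ not vanishing on $G$ is at least $\eta_X$. It is attained by one of the generators of the algebra in Definition \ref{defn:invariants}(4). So some element of $R^+$ of positive degree, and hence some element of $R_{m_0}^+$, does not vanish on $G$. Thus $R^+_{m_0}$ defines a movable linear system, and the corresponding boundary is not klt along $F$.

Apply Lemma \ref{lem:link} to this system and put $a=A_X(E)-1$. Then $R^+\subseteq R(Y)$, we have $o_E>0$ on every $R_m^+$ with $m>0$, and $aE\sim-kK_Y$ with $k\ge1$. Since $\tau_X>2A_X$, for large and divisible $l$ there is a nonzero $\sigma_+\in R_l(X)$ with $w(\sigma_+)\ge lA_X$. A general $\sigma_-\in R_l(X)$ has $w(\sigma_-)=-lA_X$ and $o_E(\sigma_-)=-la$. Then $\sigma_+\sigma_-\in R^+$, and so $o_E(\sigma_+)>la$. Hence the effective divisor $\dv_Y(\sigma_+)\sim-lK_Y$ is strictly larger than $laE\sim-klK_Y$. This is impossible, so $X$ is K-stable.
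\end{proof}

It remains to prove Theorem \ref{thm:factorial}. For this we construct a zero-dimensional lc center from sections whose weight in a given filtration is at least the average.

\begin{prop}\label{prop:center}
Let $Z$ be an integral projective variety of dimension $d\ge1$, let $H$ be an ample Cartier divisor on $Z$, and let $\epsilon>0$. Put $V_m=H^0(Z,mH)$ and $N_m=\dim V_m$. Then the following holds for all $m\gg0$.

Let $Z_1\subsetneq Z$ be closed. Take a decreasing filtration of $V_m$ with weight function $\wt$, and let $mN_mS_m$ be the total weight of a compatible basis. Then there are a smooth point $x\in Z\setminus Z_1$, nonzero sections $s_i\in V_m$ and numbers $a_i\in\bQ_{\ge0}$ such that, with $\Delta=\sum a_i\dv(s_i)$ and $\lambda=m\sum a_i$:
\begin{enumerate}
\item $(Z,\Delta)$ is lc at $x$ and $\{x\}$ is an lc center;
\item $\lambda\le d+1+\epsilon$ and $\sum a_i\wt(s_i)\ge\lambda S_m$.
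\end{enumerate}
\end{prop}

\begin{proof}
Choose a countable algebraically closed field $k_0\subset\bC$ over which $Z$, $H$, $Z_1$ and the filtration are defined. Call a closed point or a subvariety of $Z$ \emph{free} if it lies in no proper closed subset defined over $k_0$. Free points are smooth and lie outside $Z_1$. A very general point of a free subvariety is free.

\smallskip\noindent\emph{Step 1: divisors attached to a free subvariety $W$.}
The $k_0$-derivations of $\bC$ act on $\cO_Z$ and on each $V_l$, and they preserve the filtration of $V_m$. Let $y\in W$ be a free point at which $W$ is smooth, and let $g_1,\dots,g_d$ be \'etale coordinates at $y$ defined over $k_0$. The numbers $g_i(y)$ are algebraically independent over $k_0$. So there are derivations $\partial_j$ with $\partial_j(g_i-g_i(y))=\delta_{ij}$, and these span the tangent space of $Z$ at $y$. After renumbering we can therefore find regular parameters $t_1,\dots,t_h$ of $\cO_{Z,W}$ with $\partial_jt_i|_W=\delta_{ij}$ for $i,j\le h$.

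A nonzero $s\in V_l$ has a leading form $\sum c_\beta t^\beta$ along $W$, homogeneous in $t$, whose coefficients are rational sections of $lH|_W$. For $|\beta|$ equal to the degree of this form we have
\begin{equation}\label{eq:diff}
\beta!\,c_\beta=(\partial_1^{\beta_1}\cdots\partial_h^{\beta_h}s)|_W.
\end{equation}
Filter $V_l$ by the least exponent $\beta\in\bN^h$ that occurs, in the graded lexicographic order. Taking $c_\beta$ identifies the graded pieces with spaces $V^W_{l,\beta}$ of rational sections on $W$. By \eqref{eq:diff} they are contained in $V_l|_W$. Clearly
\[\sum\nolimits_\beta\dim V^W_{l,\beta}=N_l,\qquad V^W_{l,\beta}\cdot V_{l'}|_W\subseteq V^W_{l+l',\beta}.\]
The given filtration induces filtrations on the $V^W_{m,\beta}$, with total weight $mN_mS_m$. By \eqref{eq:diff} again, each element of $V^W_{m,\beta}$ is the restriction of a section in $V_m$ of at least the same weight.

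Choose a compatible basis of each $V^W_{m,\beta}$, and lift its elements in this way to obtain $s_1,\dots,s_{N_m}\in V_m$. We call $\Gamma=\frac1{mN_m}\sum\dv(s_i)$ a \emph{$W$-divisor}. Its support does not contain $W$, and
\begin{equation}\label{eq:weight}
\frac1{mN_m}\sum\wt(s_i)\ge S_m.
\end{equation}

Let $\nu$ be a monomial valuation that refines one with center $W$. If $s|_W\ne0$, then $\nu(s)$ depends only on $s|_W$. So $\nu$ induces a second filtration on each $V^W_{m,\beta}$. Call a $W$-divisor $\Gamma$ \emph{$\nu$-maximal} if $\nu(\Gamma)$ is maximal among $W$-divisors. The maximum is attained by bases compatible with both filtrations. If $\nu'$ refines $\nu$, then $\nu'$-maximal divisors are $\nu$-maximal.

\smallskip\noindent\emph{Step 2: a uniform estimate.}
Let $\nu$ be a monomial valuation given by $T\subseteq Z'$, parameters $x_i$ and weights $\gamma_i\in\bQ^r$. Assume that its center $W'$ is free of dimension $k>0$. Take a very general point of $T$, with image $y\in W'$. Complete the $x_i$ to local coordinates $(x,z,y_1,\dots,y_k)$ at that point, where the $y_i$ restrict on $T$ to the pull-backs of coordinates of $W'$ at $y$. Let $\nu^+$ be the monomial valuation with weights $(\gamma_i,0)$ on the $x_i$ and $(0,1)$ on the $y_i$. It refines $\nu$, its center is the free point $y$, and $A(\nu^+)=(A(\nu),k)$.

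Suppose that $\nu$ refines a monomial valuation with center $W\supseteq W'$. We claim that for $m$ large, in terms of $Z,H,\epsilon$ only, every $\nu^+$-maximal $W$-divisor $\Gamma$ satisfies
\begin{equation}\label{eq:tail}
\text{the last coordinate of }\nu^+(\Gamma)\text{ is at least }\frac k{d+1+\epsilon}.
\end{equation}

Order the monomials $x^az^by^u$ by $(a\cdot\gamma,|u|)$, and break ties lexicographically. Let $\init(s)=(a,b,u)$ be the least exponent in the Taylor expansion of a section $s$. It is additive on products. If $s|_W\ne0$, it depends only on $s|_W$. For each $(\beta,a,b)$ define subsets of $\bN^k$ by
\[\Sigma_l=\{u\mid(a,b,u)\in\init(V^W_{l,\beta}\setminus0)\},\qquad B_l=\{u\mid(0,0,u)\in\init(V_l\setminus0)\}.\]
Then $\Sigma_l+B_{l'}\subseteq\Sigma_{l+l'}$, and $\sum_{\beta,a,b}|\Sigma_l|=N_l$. The coordinate in \eqref{eq:tail} equals
\[\frac1{mN_m}\sum_{\beta,a,b}\ \sum_{u\in\Sigma_m}|u|.\]

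If $s|_{W'}\ne0$, then $\init(s)=(0,0,u)$, where $u$ is the initial exponent of $s|_{W'}$. So $|B_l|\ge\dim V_l|_{W'}$. Fix $e$ with $eH$ very ample. Then $B_e$ contains $0$ and the unit vectors, so $B_{de}\supseteq\{0,1\}^k$. In the embedding by $eH$, the variety $W'$ has degree at least $e^k$. A general projection of $W'$ to a hypersurface in $\bP^{k+1}$ shows that $\dim V_{le}|_{W'}\ge e^k(l-e^k)^k/k!$ for $l\ge e^k$. Put $C=de+e^{d+1}$. For every multiple $q>C$ of $e$ we obtain
\[B_q\supseteq B_{q-de}+\{0,1\}^k,\qquad(k!\,|B_{q-de}|)^{1/k}\ge q-C.\]

For nonempty finite sets $\Sigma,B\subset\bZ^k$, the number $|\Sigma+B+\{0,1\}^k|$ is the volume of $(\Sigma+[0,1]^k)+(B+[0,1]^k)$. By Brunn--Minkowski it is at least $(|\Sigma|^{1/k}+|B|^{1/k})^k$. Thus $f_l=(k!\,|\Sigma_l|)^{1/k}$ satisfies $f_{l+q}\ge f_l+q-C$ whenever $\Sigma_l\neq\emptyset$. In all cases it follows that
\[f_{l+q}^{k+1}-f_l^{k+1}\ge(k+1)!\,(q-C)\,|\Sigma_l|.\]
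Among subsets of the positive orthant with given volume, the integral of $|u|=\sum u_i$ is smallest on a simplex $\{|u|\le f\}$. Applying this to $\Sigma_m+[0,1]^k$ gives
\[\sum_{u\in\Sigma_m}\Big(|u|+\frac k2\Big)\ge\frac{k\,f_m^{k+1}}{(k+1)!}\ge k(q-C)\sum_{1\le i\le m/q}|\Sigma_{m-iq}|.\]
Summing over $(\beta,a,b)$, we see that the coordinate in \eqref{eq:tail} is at least $k$ times
\[\frac{q-C}{mN_m}\sum_{1\le i\le m/q}N_{m-iq}-\frac1{2m}.\]
This number depends only on $Z,H,q,m$, and tends to $\frac{1-C/q}{d+1}$ as $m\to\infty$. Taking first $q$ and then $m$ large proves \eqref{eq:tail}.

\smallskip\noindent\emph{Step 3: cutting down the center.}
Fix $m$ as in Step 2. We construct monomial valuations $\nu_0,\dots,\nu_r$, each refining the previous one, with free centers $W_0\supsetneq\dots\supsetneq W_r$. We also construct $\lambda_0,\dots,\lambda_{r-1}\in\bQ_{\ge0}$ with sum at most $d+1+\epsilon$, such that the following holds.
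\begin{itemize}
\item[$(\mathrm I_r)$] For all choices of $\nu_r$-maximal $W_j$-divisors $\Gamma_j$ $(j<r)$, the pair $(Z,\sum_{j<r}\lambda_j\Gamma_j)$ is lc at every free point of $W_r$, and $\nu_r$ is an lc place of it.
\end{itemize}
Start with the trivial valuation $\nu_0$ and $W_0=Z$. Suppose that $(\mathrm I_r)$ holds and $k=\dim W_r>0$. Define
\[\lambda_r=\min\ \lct_x\Big(Z,\sum\nolimits_{j<r}\lambda_j\Gamma_j;\ \Gamma_r\Big),\]
where the $\Gamma_j$ for $j<r$ are as in $(\mathrm I_r)$, $\Gamma_r$ is any $W_r$-divisor, and $x$ is any free point of $W_r$. These data lie in a bounded family with fixed coefficients. So the threshold takes finitely many values, and the minimum exists.

To bound it, apply Step 2 to $\nu=\nu_r$. Take $x=y$, and take $\Gamma_0,\dots,\Gamma_r$ to be $\nu^+$-maximal. Suppose that $\Delta=\sum_{j<r}\lambda_j\Gamma_j+t\Gamma_r$ is lc at $y$, with $t\ge0$. Then $\nu^+(\Delta)\le(A(\nu_r),k)$, while $\nu_r(\Delta)=A(\nu_r)$. So the last coordinate of $\nu^+(\Delta)$ is at most $k$, and \eqref{eq:tail} gives $\sum_{j<r}\lambda_j+t\le d+1+\epsilon$. Hence $\sum_{j\le r}\lambda_j\le d+1+\epsilon$.

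Now take $\Gamma_0,\dots,\Gamma_r$ and $x$ attaining the minimum, and put $\Delta=\sum_{j\le r}\lambda_j\Gamma_j$. Near $x$ the pair $(Z,\Delta)$ is lc, has $\nu_r$ as an lc place, and has an lc center through $x$ contained in the support of $\Gamma_r$. An intersection of lc centers is a union of lc centers \cite[Theorem 9.1]{Fjn}. So there is an lc center $W_{r+1}$ with $x\in W_{r+1}\subsetneq W_r$. It is free because it contains $x$. By Lemma \ref{lem:refine}, $\nu_r$ is refined by an lc place $\nu_{r+1}$ of $(Z,\Delta)$ with center $W_{r+1}$.

Let $\Gamma_j'$ $(j\le r)$ be any $\nu_{r+1}$-maximal $W_j$-divisors, and put $\Delta'=\sum\lambda_j\Gamma_j'$. The $\Gamma_j'$ are also $\nu_r$-maximal. By the definition of $\lambda_r$, the pair $(Z,\Delta')$ is lc at all free points of $W_r$. Therefore
\[A(\nu_{r+1})\ge\nu_{r+1}(\Delta')\ge\nu_{r+1}(\Delta)=A(\nu_{r+1}),\]
which proves $(\mathrm I_{r+1})$. After at most $d$ steps, $W_r$ is a free point. The proposition then follows from $(\mathrm I_r)$ and \eqref{eq:weight}.
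\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factorial}]
Let $F$ be a prime divisor over $X$ with $\eta_X<A_X$. If $\tau_X=\eta_X$, then $S_X<\tau_X<A_X$. Otherwise let $D$ and $\iota$ be as in Lemma \ref{lem:SZ}. By assumption $D$ is Cartier.

We have $\iota\le n$. Indeed, if $\iota>n$, then by Kawamata--Viehweg vanishing the polynomial $\chi(\cO_X(tD))$ vanishes at $t=-1,\dots,-n$, so it equals $\binom{t+n}n$. Then $D^n=1$ and $h^0(X,D)=n+1$, which forces $X\cong\bP^n$ \cite{KO}. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
(n+1)S_X\le\iota A_X+(n+1-\iota)\eta_X.
\end{equation}

Let $S,\tau,\eta$ denote $S_X,\tau_X,\eta_X$ divided by $\iota$, so that $\ord_F(D)=\tau$. For $m\ge1$ the restriction $H^0(X,mD)\to V_m=H^0(D,mD|_D)$ is surjective. Give $V_m$ the quotient of the filtration by $\ord_F$, and define $N_m$ and $S_m$ as in Proposition \ref{prop:center}. Put $S_D=\limsup S_m$. By Lemma \ref{lem:SZ} we have $S_D\le\eta$.

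Filter $H^0(X,mD)$ by powers of the equation of $D$. This shows that its total weight for $\ord_F$ is $m\tau+\sum_{l=1}^mN_l\big((m-l)\tau+lS_l\big)$. Divide by $m\,h^0(X,mD)$ and let $m\to\infty$. Since $N_l\sim D^n\,l^{n-1}/(n-1)!$, we get
\begin{equation}\label{eq:restrict}
(n+1)S\le\tau+nS_D.
\end{equation}

Fix a small rational $\epsilon>0$. Choose an effective $\Theta\sim_\bQ D$ whose support does not contain $D$, with $\ord_F(\Theta)\ge\eta-\epsilon$. Apply Proposition \ref{prop:center} to $Z=D$ and $H=D|_D$, with $m$ large and $S_m\ge S_D-\epsilon$. We may require that $x$ is a smooth point of $X$, lies outside $\Theta$, and is not equal to the center of $F$. Lift the sections $s_i$ to $X$, preserving their weights. This gives an effective $\Delta_X\sim_\bQ\lambda D$ with
\[\Delta_X|_D=\Delta,\qquad\lambda\le n+\epsilon,\qquad\ord_F(\Delta_X)\ge\lambda(S_D-\epsilon).\]
Put
\[B=D+\Delta_X+(n+1-\lambda-\epsilon)\Theta\sim_\bQ(n+2-\epsilon)D.\]
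By inversion of adjunction, $(X,B)$ is lc at $x$ and has a divisorial lc place $E$ with center $x$. Let $\Lambda$ be a general very ample divisor through $x$, and put $B_\delta=(1-\delta)B+\delta A_X(E)\Lambda$. For small rational $\delta>0$, the divisor $(n+2)D-B_\delta$ is ample, and $x$ is an isolated point of the non-klt locus of $(X,B_\delta)$.

By Nadel vanishing, there is a section of $K_X+(n+2)D$ that is nonzero at $x$ and lies in $\cJ(X,B_\delta)$ away from $x$. Let $G\sim_\bQ(n+2-\iota)D$ be its divisor. It does not contain $D$, since $x\in D$. So Lemma \ref{lem:SZ} gives
\[(n+2-\iota)\eta\ge\ord_F(G)>\ord_F(B_\delta)-A_X.\]
Letting $\delta\to0$, we obtain
\[A_X+(n+2-\iota)\eta\ge\tau+\lambda(S_D-\epsilon)+(n+1-\lambda-\epsilon)(\eta-\epsilon).\]
Since $S_D\le\eta$, we may replace $\lambda$ by $n+\epsilon$ on the right. Letting $\epsilon\to0$ and using \eqref{eq:restrict} gives
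\[A_X+(n+1-\iota)\eta\ge\tau+nS_D\ge(n+1)S.\]
Multiplying by $\iota$ gives \eqref{eq:goal}.
\end{proof}

\begin{thebibliography}{KOW23}

\bibitem[AZ22]{AZ} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[AS95]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CO24]{CO} L. Campo and T. Okada, \emph{K-stability of Fano threefold hypersurfaces of index 1}, preprint (2024).

\bibitem[CP17]{CP} I. Cheltsov and J. Park, \emph{Birationally rigid Fano threefold hypersurfaces}, Mem. Amer. Math. Soc. 246 (2017).

\bibitem[CDS15]{CDS} X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds I--III}, J. Amer. Math. Soc. 28 (2015).

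\bibitem[Cor95]{Cor} A. Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. 4 (1995).

\bibitem[dF21]{dF} T. de Fernex, \emph{Birational rigidity and K-stability of Fano hypersurfaces with ordinary double points}, arXiv:2111.09911.

\bibitem[EKL95]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Fjn11]{Fjn} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[Fuj19]{Fuj} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\bQ$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[FO18]{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[Gr\"u60]{Gru} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. 10 (1960).

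\bibitem[Han26]{Han} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[JM12]{JM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem[KOW18]{KOW18} I.-K. Kim, T. Okada and J. Won, \emph{Alpha invariants of birationally rigid Fano three-folds}, Int. Math. Res. Not. (2018).

\bibitem[KOW23]{KOW23} I.-K. Kim, T. Okada and J. Won, \emph{K-stability of birationally superrigid Fano 3-fold weighted hypersurfaces}, Forum Math. Sigma 11 (2023).

\bibitem[KO73]{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

\bibitem[Kol11]{Kol} J. Koll\'ar, \emph{Sources of log canonical centers}, arXiv:1107.2863; see also \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013, Chapter 4.

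\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM09]{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Li17]{Li} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem[OO13]{OO} Y. Odaka and T. Okada, \emph{Birational superrigidity and slope stability of Fano manifolds}, Math. Z. 275 (2013).

\bibitem[Oka26]{Oka} T. Okada, \emph{K-stability and birational rigidity of Fano 3-fold weighted complete intersections}, arXiv:2609.01389.

\bibitem[Ope26]{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint (2026), github.com/openai/math.

\bibitem[SZ19]{SZ} C. Stibitz and Z. Zhuang, \emph{K-stability of birationally superrigid Fano varieties}, Compos. Math. 155 (2019); arXiv:1802.08381.

\bibitem[Suz18]{Suz} F. Suzuki, \emph{Birational superrigidity and K-stability of projectively normal Fano manifolds of index one}, arXiv:1810.07333.

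\bibitem[Tia15]{Tian} G. Tian, \emph{K-stability and K\"ahler--Einstein metrics}, Comm. Pure Appl. Math. 68 (2015).

\bibitem[Zhu20]{Z} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. 169 (2020); arXiv:1802.08389.

\end{thebibliography}

\end{document}
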